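\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage{amssymb,enumitem}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{problem}[theorem]{Problem}

\DeclareMathOperator{\se}{se}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\hd}{hd}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calX}{\mathcal{X}}
\let\leq\leqslant
\let\geq\geqslant
\setlist[enumerate]{label=\textup{(\roman*)},noitemsep}
\setlist[itemize]{noitemsep}

\begin{document}
\title[Planar Cover Graphs and Standard Examples]{Planar Cover Graphs and Standard Examples:\\ A Linear Bound on Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

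\begin{abstract}
A poset containing the standard example $S_s$ has dimension at least $s$. We prove that for posets with planar cover graphs this obstruction determines the dimension up to a constant factor: If $s$ is the order of a largest standard example in such a poset, then its dimension is $\mathcal{O}(s)$. The best previous bound was $\mathcal{O}(s^8)$, due to Blake, Hodor, Micek, Seweryn, and Trotter. The proof gives a polynomial-time constant-factor approximation algorithm for the dimension of posets with planar cover graphs.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{dimension} $\dim(P)$ of a finite poset $P$ is the least number of linear orders whose intersection is $P$. The simplest reason for it to be large is a \emph{standard example} $S_m$ ($m\geq 2$), which has elements $a_1,\dots,a_m,b_1,\dots,b_m$ and only the relations $a_i<b_j$ for $i\neq j$. Let $\se(P)$ be the largest $m$ such that $S_m$ is an induced subposet of $P$, and let $\se(P)=1$ if there is none. Then $\dim(P)\geq\se(P)$. In general, no function of $\se(P)$ bounds the dimension from above.

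One hopes for more when the \emph{cover graph} of $P$, whose edges are the cover relations, is sparse. Planarity alone does not bound the dimension, but the known constructions, such as Kelly's~\cite{Kelly}, all contain large standard examples. Whether this is unavoidable was asked in the early 1980s. For a long time, progress required a bound on the height. Streib and Trotter~\cite{ST} bounded the dimension of posets with planar cover graphs in terms of their height. Joret, Micek, Ossona de Mendez, and Wiechert~\cite{JMOW} explained such results through weak coloring numbers, and carried them as far as nowhere dense classes. Their bounds use a radius proportional to the height, and so give no control over tall posets.

More recently, the following bounds were obtained with no assumption on the height:
\begin{itemize}
\item $\dim(P)\leq 2\se(P)+2$ if the cover graph is planar and $P$ has a least element~\cite{BMT};
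\item $\dim(P)$ is bounded in terms of $\se(P)$ and the treewidth of the cover graph~\cite{JMPW};
\item $\dim(P)\leq 64s^6(s+3)^2+12$, where $s=\se(P)$, if the cover graph is planar~\cite{PD1};
\item $\dim(P)\leq 96\se(P)+672$ if $P$ has a planar diagram, that is, a plane drawing in which all cover relations go upwards~\cite{PD2}.
\end{itemize}
The third result, by Blake, Hodor, Micek, Seweryn, and Trotter, answered the question above and left a gap between $s$ and $s^8$. We close this gap.

\begin{theorem}\label{thm:main}
There is a constant $C$ such that every poset $P$ with a planar cover graph satisfies
\[
\se(P)\leq\dim(P)\leq C\cdot\se(P).
\]
\end{theorem}

We obtain $C=2\cdot10^{10}$ and have not tried to optimize this value.

The proof in~\cite{PD1} has two parts. The first is a reduction that loses only a constant factor, and we use it unchanged (Theorem~\ref{thm:reduction}). The second takes the product of six colorings, each with a number of colors depending on $s$. We replace the second part by an argument in which $s$ is paid for once. Using a constant number of colors, we break the problem into independent pieces on which dimension is governed \emph{exactly} by standard examples. We describe these pieces first.

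It is convenient to work in a finite acyclic digraph, writing $u\leq v$ if there is a directed path from $u$ to $v$, possibly trivial. A \emph{pair} is an ordered pair $(a,b)$ of vertices with $a\not\leq b$. We call $a$ its \emph{row} and $b$ its \emph{column}. Pairs $(x_1,y_1),\dots,(x_k,y_k)$ with $k\geq2$ form an \emph{alternating cycle} if $x_i\leq y_{i+1}$ for all $i$, cyclically. They form a \emph{strict cycle} if moreover no other relation $x_i\leq y_j$ holds. For a set $I$ of pairs, let $\chi(I)$ be the least number of colors in a coloring of $I$ with no monochromatic strict cycle. If $I$ is the set of all incomparable pairs of a poset that is not a chain, then $\chi(I)$ is its dimension~\cite{TM}. As in~\cite{JMOW}, we repeatedly use that $\chi$ is subadditive, and that $\chi(I)=\max_j\chi(I_j)$ whenever $I$ is partitioned into sets $I_j$ so that every strict cycle lies in one of them.

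Two pairs \emph{conflict} if they form an alternating cycle. Let $s(I)$ be the largest number of pairwise conflicting pairs that can be formed from rows of $I$ and columns of $I$; these pairs need not belong to $I$. If $m\geq3$, then $m$ pairwise conflicting pairs in a poset induce $S_m$. Hence $s(I)\leq\max\{2,\se(P)\}$ for every set $I$ of pairs in a poset $P$.

Two relations $a\leq b$ and $a'\leq b'$ are \emph{independent} if $a\not\leq b'$ and $a'\not\leq b$. We say that $I$ is \emph{aligned} if its rows and its columns can be linearly ordered, both orders being denoted by $\prec$, so that any two independent relations from rows to columns satisfy $a\prec a'\iff b\prec b'$. Equivalently,
\begin{equation}\label{eq:aligned}
a\leq b,\quad a'\leq b',\quad a\prec a',\quad b'\prec b\qquad\Longrightarrow\qquad a\leq b'\ \text{ or }\ a'\leq b.
\end{equation}
This is a form of the ABA-free condition of Keszegh and P\'alv\"olgyi~\cite{KP}. It holds for the doubly exposed sets of Kozik, Micek, and Trotter~\cite{KMT}, for which they proved a polynomial bound in terms of standard examples.

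\begin{theorem}\label{thm:aligned}
If $I$ is aligned, then $\chi(I)\leq s(I)$.
\end{theorem}

The following notation is used throughout the paper. Given a strict cycle whose columns are linearly ordered, we call them $c_1,\dots,c_k$ in that order, and we let $a_i$ be the row with $a_i\leq c_i$. The pairs of the cycle are then
\[
p_i=(a_i,c_{\pi(i)})\qquad(i\in[k]),
\]
where $\pi$ is a cyclic permutation of $[k]=\{1,\dots,k\}$. We call $p_i$ \emph{rightward} if $\pi(i)>i$, and \emph{leftward} otherwise. The pair $p_1$ is rightward and $p_k$ is leftward. For every $t\in[k-1]$ there is an $i$ with $i\leq t<\pi(i)$.

\begin{proof}[Proof of Theorem~\ref{thm:aligned}]
We color all pairs formed from rows and columns of $I$. Write $(a,b)\lhd(a',b')$ if $a\prec a'$ and $b'\prec b$. Define $\gamma$ recursively along this partial order. Let $\gamma(p)$ be $1$ plus the largest $m$ such that $p$ lies on an alternating cycle in which every other pair $q$ satisfies $q\lhd p$ and $\gamma(q)\geq m$. If there is no such cycle, let $\gamma(p)=1$.

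Suppose that all pairs of a strict cycle have color $m$. With $c_1\prec\dots\prec c_k$ we have $a_1\prec\dots\prec a_k$. We claim that $\gamma(a_t,c_{t+1})\geq m$ for all $t\in[k-1]$. We may assume that $m\geq2$. Choose $p_i=(a_i,c_j)$ with $i\leq t<j$, and a cycle witnessing $\gamma(p_i)=m$. On this cycle, let $d$ be the column of the pair following $p_i$, and let $u$ be the row of the pair preceding $p_i$. Then $a_i\leq d$ and $u\leq c_j$. Applying~\eqref{eq:aligned} with the relations $a_t\leq c_t$ and $a_{t+1}\leq c_{t+1}$ where necessary, we get $a_t\leq d$ and $u\leq c_{t+1}$. Thus $(a_t,c_{t+1})$ can replace $p_i$ in the witnessing cycle, which proves the claim. Now $p_k$ forms an alternating cycle with the pairs $(a_t,c_{t+1})$ for $t=k-1,\dots,\pi(k)$, all of which precede it in $\lhd$. Hence $\gamma(p_k)>m$, a contradiction.

It remains to bound $\gamma$. We prove the following by induction on $m$: If $\gamma(p)\geq m$, then there is a set $Q$ of $m$ pairwise conflicting pairs such that every $q\rhd p$ conflicting with $p$ conflicts with all of $Q$. For $m=1$ take $Q=\{p\}$.

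Let $m\geq2$ and $p=(a,b)$. Take a shortest alternating cycle $p=q_0,q_1,\dots,q_r$ with $q_i\lhd p$ and $\gamma(q_i)\geq m-1$ for $i\geq1$. Write $q_r=(u,d)$, and let $u'$ be the row of $q_{r-1}$. Then $u\leq b$, $u'\leq d$, and $b\prec d$. By minimality $u'\not\leq b$, and $a\not\leq d$ unless $r=1$. So $q'=(u',b)$ is a pair conflicting with $q_r$, and $q_r\lhd q'$ by~\eqref{eq:aligned}. Let $Q$ consist of $q'$ and the $m-1$ pairs given by induction for $q_r$. These $m$ pairs conflict pairwise.

Let $q=(x,y)\rhd p$ conflict with $p$, so that $a\leq y$ and $x\leq b$. We apply~\eqref{eq:aligned} three times. From $u\leq b$ and $a\leq y$ we get $u\leq y$. From $u'\leq d$ and $x\leq b$ we get $x\leq d$. From $u'\leq d$ and $a\leq y$ we get $u'\leq y$ if $r>1$, and this is trivial if $r=1$. Thus $q$ conflicts with $q'$ and with $q_r$. As $q\rhd q_r$, it conflicts with all of $Q$.
\end{proof}

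In Section~\ref{sec:planar} we derive Theorem~\ref{thm:main} from Theorem~\ref{thm:aligned}. Section~\ref{sec:applications} contains the approximation algorithm and a geometric consequence, and Section~\ref{sec:open} lists what remains open.

\section{Planar Cover Graphs}\label{sec:planar}

After the reduction of~\cite{PD1}, all columns lie in the set $Y$ of vertices above a root, and rows reach them through edges entering $Y$. We first bound $\chi$ when all rows reach one such edge (Lemma~\ref{lem:common}). We then show that, up to a constant factor, parts of the graph that interact only through $Y$ can be treated separately (Lemma~\ref{lem:pieces}). This lets us layer the graph outside $Y$. Finally, we prove that the same separation is possible after the preceding layers are removed (Lemma~\ref{lem:public}). Each remaining part has two edges such that each of its rows reaches one of them.

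\subsection{Instances}

Let $G$ be an acyclic digraph drawn in the plane without crossings. Let $\rho$ be a vertex, the \emph{root}, joined to infinity by a simple curve otherwise disjoint from $G$, the \emph{anchor}. Put
\[
Y=\{v:\rho\leq v\},\qquad W=V(G)-Y.
\]
No edge goes from $Y$ to $W$. An edge $e$ from $W$ to $Y$ is an \emph{entry}, and $\hd(e)$ is its head. For $v\in Y$ we put $\hd(v)=v$. The entries \emph{of a set} $X\subseteq W$ are those with tail in $X$. For $a\in W$ let $U(a)=\{v\in W:a\leq v\}$. The entries \emph{of $a$} are those of $U(a)$.

Directed paths starting at $\rho$ are compared at the vertex where they first diverge, using the clockwise order that starts from their last common edge (or from the anchor). This tells which path is \emph{left} of the other. The leftmost paths from $\rho$ to the vertices of $Y$ form a tree $T_L$, and the rightmost paths form a tree $T_R$. In both trees we attach each entry to its head as an additional leaf. The \emph{nodes} are the vertices of $Y$ and the entries.

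Let $T\in\{T_L,T_R\}$. We write $T(x)$ for the path from $\rho$ to a node $x$; for an entry, this path ends with that edge. If neither of $x,y$ is an ancestor of the other, then $x$ is \emph{left of $y$ in $T$} when $T(x)$ is left of $T(y)$. From now on, $\prec$ is the left-to-right preorder of $T_R$, and the words \emph{before}, \emph{after}, \emph{between}, \emph{first}, and \emph{last} refer to it. Every statement has a \emph{mirror image}, obtained by reflecting the drawing, which exchanges left with right and $T_L$ with $T_R$.

For $v\in Y$, let $K(v)$ be the subgraph induced by $\{u\in Y:u\leq v\}$. The \emph{shadow} $\sh(v)$ is the complement of the unbounded face of $K(v)$. If $u\leq v$, then $\sh(u)\subseteq\sh(v)$. An entry is \emph{outside} a shadow if its tail is.

An \emph{instance} consists of $G$, $\rho$, the anchor, and a set $I$ of pairs with rows in $W$ and columns in $Y$, such that:
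\begin{enumerate}[label=\textup{(I\arabic*)}]
\item\label{I1} $a\notin\sh(b)$ for every $(a,b)\in I$;
\item\label{I2} of any two columns of a strict cycle in $I$, neither lies in the shadow of the other, and one is left of the other in both $T_L$ and $T_R$.
\end{enumerate}

\begin{theorem}[Blake, Hodor, Micek, Seweryn, and Trotter~\cite{PD1}]\label{thm:reduction}
For every poset $P$ with a planar cover graph there is an instance with $s(I)\leq\max\{2,\se(P)\}$ and $\dim(P)\leq4\max\{1,\chi(I)\}+12$.
\end{theorem}

This combines the two reductions summarized in~\cite[Section~2]{PD1}, from a poset to an instance and from an instance to a good instance. Two remarks are needed to match the terminology. First, $\sh(v)$ is the set called $\operatorname{shad}_0(v)$ there. The latter is the region enclosed by $T_L(v)$ and $T_R(v)$, up to the first common vertex at which they continue inside that region, or up to $v$ if there is none. It contains $K(v)$, since a path from $\rho$ to $v$ that left it would be left of $T_L(v)$, be right of $T_R(v)$, or close a directed cycle. Second, rows are allowed to lie in $Y$ in~\cite{PD1}. We replace such a row $a$ by a new vertex drawn close to $a$, with a single edge directed to $a$. This changes no relation between rows and columns.

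Fix an integer $s\geq2$. All instances below are assumed to satisfy $s(I)\leq s$. We may pass to a subset of $I$. We may also delete vertices that lie on no path from a row to a column, provided that what remains of $Y$ is a downset of $Y$. The result is again an instance.

Most of the topology we need is in the next lemma.

\begin{lemma}\label{lem:topology}
Let $X\subseteq W$ induce a connected subgraph and have entries $e\prec e'$.
\begin{enumerate}
\item\label{t:cross} If a connected set $X'\subseteq W$ disjoint from $X$ has an entry between $e$ and $e'$, then all its entries are between $e$ and $e'$.
\item\label{t:enclose} If some vertex between $e$ and $e'$ is outside $\sh(v)$, then $X$ is disjoint from $\sh(v)$.
\end{enumerate}
Moreover, the following hold.
\begin{enumerate}[resume]
\item\label{t:ray} Let $u\leq v$ in $Y$, and let $x$ be a node outside $\sh(v)$ with $u\not\leq\hd(x)$. Then, in each of the two trees, $u$ and $v$ are both left of $x$ or both right of $x$.
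\item\label{t:order} Let $K$ be a nonempty downset of $Y$. The entries that have heads in $K$ and are outside $\sh(v)$ for all $v\in K$ lie in the unbounded face of $G[K]$. In both trees, their order is the order along the boundary of that face, starting from the anchor.
\end{enumerate}
\end{lemma}

\begin{proof}
Observe that the vertices of $T(x)$ in $K(v)$ form an initial segment of $T(x)$, and that the rest of $T(x)$ lies in a single face of $K(v)$.

The edges $e,e'$, a path in $X$, and a path of $T_R$ form a simple closed curve $\Gamma$. Since the anchor is outside $\Gamma$, the nodes between $e$ and $e'$ lie on $\Gamma$ or hang from it on the inside, and all other entries hang from it on the outside. This gives~\ref{t:cross}. If $X$ meets $\sh(v)$, then $X$ lies in a bounded face of $K(v)$, so $\Gamma\subseteq\sh(v)$ by the observation. Then the inside of $\Gamma$ lies in $\sh(v)$ too, which gives~\ref{t:enclose}.

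For~\ref{t:ray}, follow the anchor and then $T(x)$ until just after it leaves $K(v)$. We are now in the unbounded face of $K(v)$, and we continue inside it to infinity, avoiding the anchor. This yields a simple closed curve on the sphere that meets $K(v)$ only in $T(x)$. A directed path from $u$ to $v$ lies in $K(v)$ and avoids $T(x)$, because $u\not\leq\hd(x)$. So $u$ and $v$ are on the same side of the curve, and $T(u)$ and $T(v)$ leave $T(x)$ on that side.

For~\ref{t:order}, recall Janiszewski's theorem (see~\cite{Newman}): If two closed subsets of the sphere have connected intersection and neither separates two given points, then neither does their union. Nonempty downsets of $Y$ induce connected subgraphs, and $G[K]$ is the union of the graphs $K(v)$ with $v\in K$. So the first assertion follows by induction. Deleting the edges of $G[K]$ outside a spanning tree does not change the order in which the boundary walk meets these entries.
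\end{proof}

We mostly use~\ref{t:ray} in the following form. Let $e,f$ be entries and let $y$ be a node, with $f$ outside $\sh(\hd(y))$. Then
\begin{equation}\label{eq:under}
f\text{ is between }e\text{ and }y,\quad\hd(e)\leq\hd(y)\qquad\Longrightarrow\qquad\hd(e)\leq\hd(f).
\end{equation}
Also, let $e_1\prec e_2\prec e_3\prec e_4$, where $e_1,e_3$ are entries of $a$ and $e_2,e_4$ are entries of $a'$. By~\ref{t:cross}, any two paths from $a$ to the tails of $e_1,e_3$ together meet any two paths from $a'$ to the tails of $e_2,e_4$. In particular,
\begin{equation}\label{eq:swap}
e_2\text{ or }e_4\text{ is an entry of }a,\qquad\text{and}\qquad e_1\text{ or }e_3\text{ is an entry of }a'.
\end{equation}

In a strict cycle we number the columns $c_1,\dots,c_k$ from left to right, and we fix an entry $e_i$ on a path from $a_i$ to $c_i$. Say that an entry $e$ is \emph{properly left} of a vertex $b$ if it is left of $b$ in both trees and $b\notin\sh(\hd(e))$. \emph{Properly right} is the mirror notion.

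\begin{lemma}\label{lem:cycle}
In a strict cycle, if $i<j$, then $e_i$ is properly left of $c_j$, $e_j$ is properly right of $c_i$, and $e_i$ is left of $e_j$ in both trees.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:topology}\ref{t:ray} with $u=\hd(e_i)$, $v=c_i$, and $x=c_j$. Together with $c_j\notin\sh(c_i)\supseteq\sh(\hd(e_i))$, this gives the first assertion. The second is its mirror image. The path from $a_j$ to $c_j$ avoids $K(c_i)$, so $e_j$ is outside $\sh(c_i)$. Taking $x=e_j$ now gives the third.
\end{proof}

\subsection{Rows with a common entry}

An instance is \emph{clean} if $W$ is disjoint from all shadows. In a clean instance,~\eqref{eq:under} needs no hypothesis on shadows, and both trees order the entries in the same way. All instances in this subsection are clean.

We have two sources of aligned sets. Call a set $F$ of relations from rows to columns \emph{nested} if the sets of columns that $F$ assigns to the rows form a chain under inclusion. For example, the relations that pass through a vertex of a fixed directed path are nested.

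\begin{lemma}\label{lem:nested}
If the relations from rows of $I$ to columns of $I$ are the union of two nested sets, then $\chi(I)\leq s$.
\end{lemma}

\begin{proof}
Let the sets be $F_1$ and $F_2$. Order the rows, and the columns, by their degrees in $F_1$. Of two independent relations exactly one lies in $F_1$, and it has both the later row and the later column. So $I$ is aligned and Theorem~\ref{thm:aligned} applies.
\end{proof}

\begin{lemma}\label{lem:exposed}
Let $\calL$ be an initial or a final segment of the entries. Suppose that every row has an entry in $\calL$, and that no path from a row to a column uses an entry in $\calL$. Then $\chi(I)\leq s$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:topology}\ref{t:order}, there is a curve that starts at $\rho$, runs alongside the outer boundary of $G[Y]$, and crosses exactly the entries in $\calL$. End each of these edges where it meets the curve, and contract the part of the curve containing these points to a new vertex $z$. The relations between rows and columns are unchanged, every row is below $z$, and a curve $\Gamma$ joins $z$ to $\rho$ without crossing the graph.

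Choose a tree directed away from $\rho$ that contains all columns, and a tree directed towards $z$ that contains all rows. Order the columns by the clockwise preorder of the first tree and the rows by the counterclockwise preorder of the second, starting from $\Gamma$ in both cases.

Let $a\leq b$ and $a'\leq b'$ be independent. Then $b,b'$ are incomparable, and so are $a,a'$. Let $u$ be the vertex where the tree paths to $b$ and $b'$ separate, and let $v$ be the vertex where the tree paths from $a$ and $a'$ merge. Walk from $u$ along the first tree to $b$, backwards along a directed path to $a$, and along the second tree to $v$. Do the same for $b'$ and $a'$. No vertex is both above $a$ and below $b'$, or both above $a'$ and below $b$. Hence the two walks meet only at their ends. For the same reason, they meet the path through $u$, $\rho$, $\Gamma$, $z$, $v$ only at their ends. After removing loops we have three internally disjoint paths from $u$ to $v$, and their cyclic orders at $u$ and at $v$ are opposite. Thus $I$ is aligned.
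\end{proof}

\begin{lemma}\label{lem:twosided}
Let $\calL$ be an initial segment and $\calR$ a final segment of the entries, with all columns after $\calL$ and before $\calR$. If every row has an entry in $\calL$ and an entry in $\calR$, then $\chi(I)\leq6s$.
\end{lemma}

\begin{proof}
Call an entry \emph{useful} if its head is below a column, and \emph{middle} if it is not in $\calL\cup\calR$. If $e\prec f$ are in $\calL$ and $e$ is useful, then $\hd(e)\leq\hd(f)$ by~\eqref{eq:under}. Hence the relations that use $\calL$ are nested. The same holds for $\calR$, with the order reversed. We split $I$ into six sets, each covered by Lemma~\ref{lem:nested} or Lemma~\ref{lem:exposed}.

The first set consists of the pairs whose row has no useful entry in $\calL$, and the second of those whose row has none in $\calR$. Lemma~\ref{lem:exposed} applies to both. For any other row $a$, let $l(a)\in\calL$ and $r(a)\in\calR$ be its first and last useful entries.

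The third set consists of the pairs for which the heads of $l(a)$ and $r(a)$ have a common upper bound $v$. Each middle entry lies between $v$ and one of $l(a),r(a)$, so its head is above $a$ by~\eqref{eq:under}. Thus no middle entry leads to a column of this set, and Lemma~\ref{lem:nested} applies.

Among the rows of the remaining pairs, choose $x$ with $l(x)$ as early as possible. The fourth set consists of the remaining pairs whose column is not above $\hd(l(x))$. No remaining row reaches such a column through $\calL$, so Lemma~\ref{lem:exposed} applies.

Every pair $(a,b)$ that is still left satisfies $\hd(l(x))\leq b$. So $l(x)$ is not an entry of $a$, and $l(x)\prec l(a)$. If $e$ is a middle entry of $x$, then~\eqref{eq:swap} for $l(x)\prec l(a)\prec e\prec r(a)$ shows that $e$ is an entry of $a$. Hence no middle entry of $x$ leads to $b$. Neither does $r(x)$, as $x$ is not a row of the third set.

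The fifth set consists of these pairs with $r(a)\preceq r(x)$. Their rows reach none of their columns through $\calR$, so Lemma~\ref{lem:exposed} applies. In the sixth set $r(x)\prec r(a)$, so $r(a)$ is not an entry of $x$. If $e$ is a middle entry of $a$, then~\eqref{eq:swap} for $l(x)\prec e\prec r(x)\prec r(a)$ shows that $e$ is an entry of $x$. So no relation within this set uses a middle entry, and Lemma~\ref{lem:nested} applies.
\end{proof}

\begin{lemma}\label{lem:common}
If all rows have a common entry $w$, then $\chi(I)\leq34s$.
\end{lemma}

\begin{proof}
We show that $\chi(I)\leq17s$ if all columns are before $w$. The argument is invariant under reversing $\prec$, so this suffices.

Call the entries $e\succeq w$ \emph{late}, and identify them with $1,\dots,N$ in order, so that $w=1$. A late entry is \emph{useful} if its head is below a column. The entry $w$ is not useful. By~\eqref{eq:under}, the heads of the useful late entries form a chain, with later entries lower. Let $r(a)$ be the last useful late entry of $a$, or $w$ if there is none. For a node $x\prec w$, let $\varphi(x)$ be the first useful late entry whose head is below $\hd(x)$, or $\infty$ if there is none. A row $a$ reaches a column $b$ through a late entry exactly when $r(a)\geq\varphi(b)$. In particular, $r(a)<\varphi(b)$ for $(a,b)\in I$. By~\eqref{eq:under},
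\begin{equation}\label{eq:phi}
\varphi(e)\leq\varphi(x)\quad\text{whenever $e$ is an entry and }x\prec e\prec w.
\end{equation}

The pairs with $\varphi(b)=\infty$ need at most $s$ colors by Lemma~\ref{lem:exposed}, and we discard them. Let $\tau(a)$ be the maximum of $\varphi(e)$ over the entries $e\prec w$ of $a$, or $0$ if there are none. Define
\[
n_0=N,\qquad n_{i+1}=\min\bigl(\{n_i-1\}\cup\{r(a):a\text{ is a row with }\tau(a)>n_i\}\bigr).
\]
A pair $(a,b)$ has \emph{level} $i$ if $n_{i+1}<\varphi(b)\leq n_i$.

Suppose that $(a,b)$ has level $j$, that $(a',b')$ has level $i\leq j-2$, and that $a\leq b'$. Then $\varphi(b')>\varphi(b)>r(a)$, so $a$ reaches $b'$ through an entry $e\prec w$. Hence $\tau(a)\geq\varphi(e)\geq\varphi(b')>n_{i+1}$. This gives $n_{i+2}\leq r(a)<\varphi(b)\leq n_j$, a contradiction. So a strict cycle whose levels all have the same parity lies in one level. It remains to color a level $i$ with $8s$ colors.

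Let $\calL$ be the set of entries $e\prec w$ with $\varphi(e)>n_i$. By~\eqref{eq:phi}, it is an initial segment that is before all columns of the level. The pairs with $r(a)\leq n_{i+1}$ need at most $s$ colors, by Lemma~\ref{lem:exposed} applied to the late entries. The pairs whose row has an entry in $\calL$ need at most $6s$ colors, by Lemma~\ref{lem:twosided}.

Suppose that some pair $(a,b)$ is left. Then $n_{i+1}<r(a)<\varphi(b)\leq n_i$, so $n_{i+1}=r(x)$ for a row $x$ with an entry $f\in\calL$. Fix paths $P$ and $Q$ from $x$ to the tails of $f$ and $r(x)$, respectively. For any row $a$ that is left and any entry $e\prec w$ of $a$, we have $f\prec e\prec r(x)\prec r(a)$. Now $f$ is not an entry of $a$, and $r(a)$ is not an entry of $x$. So by Lemma~\ref{lem:topology}\ref{t:cross}, every path from $a$ to the tail of $e$ meets $Q$. Thus every relation among the pairs that are left passes through $Q$ or through a late entry. By Lemma~\ref{lem:nested}, these pairs need at most $s$ colors.
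\end{proof}

\subsection{Separating pieces}

We return to arbitrary instances. The next lemma is a simple leveling of a tree, in the spirit of Gy\'arf\'as's treatment of overlap graphs~\cite{Gyarfas}.

\begin{lemma}\label{lem:levels}
Let $\calB$ be a finite laminar family of nonempty sets with a largest member, viewed as a rooted tree. Suppose that some ordered pairs $(B,B')$ of members with $B\supseteq B'$ are designated as \emph{links}. There is a function $\lev\colon\calB\to\mathbb{N}$, nondecreasing from a member to its children, such that:
\begin{enumerate}[label=\textup{(L\arabic*)}]
\item\label{L1} $\lev(B')\leq\lev(B)+1$ for every link $(B,B')$;
\item\label{L2} if $D$ has the same level as its parent, then some link $(B,B')$ satisfies $B'\subseteq D$ and $\lev(B)<\lev(D)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\calB_0$ consist of the root. Let $\calB_{i+1}$ consist of $\calB_i$, the children of its members, and all members that contain $B'$ for some link $(B,B')$ with $B\in\calB_i$. Put $\lev(D)=\min\{i:D\in\calB_i\}$.
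\end{proof}

A \emph{block} is a single node, or an interval of $\prec$ that starts at a vertex and ends at the last descendant in $T_R$ of one of its children. Blocks form a laminar family. For an entry $e$, the interval $B(e)$ from $\hd(e)$ to $e$ is the parent of the block $\{e\}$, and its other child is $B(e)-\{e\}$. Every node $x\in B(e)$ satisfies $\hd(e)\leq\hd(x)$. Conversely, for a vertex $v$,
\begin{equation}\label{eq:block}
v\prec e,\quad\hd(e)\leq v\qquad\Longrightarrow\qquad v\in B(e).
\end{equation}
Indeed, otherwise $T_R(\hd(e))$ would be right of $T_R(v)$, and it would extend to a path to $v$ that is right of the rightmost one.

Let $Z\subseteq W$ be such that $U(z)\subseteq Z$ for all $z\in Z$. An entry is \emph{public} if its tail is in $Z$, and \emph{private} otherwise. The components of $G[W-Z]$ are called \emph{pieces}. For a pair $p=(a,b)$ with $a\notin Z$, let $X(p)$ be the piece containing $a$. It contains $U(a)-Z$. In a strict cycle we write $X_i$ for $X(p_i)$.

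The pair $p$ has \emph{left support} if $a\notin Z$ and $X(p)$ has an entry properly left of $b$. \emph{Right support} is the mirror notion. By Lemma~\ref{lem:cycle}, if $e_i$ is private, then $p_i$ has left support when it is rightward, and right support when it is leftward.

\begin{lemma}\label{lem:pieces}
The pairs with both left and right support can be colored with $64$ colors so that the following holds. Suppose that a monochromatic strict cycle satisfies
\begin{equation}\label{eq:H}
\text{if $e_i$ is public, then $i\in\{1,k\}$ and $X_i=X_{\pi^{-1}(i)}$.}
\end{equation}
Then all its rows lie in one piece.
\end{lemma}

\begin{proof}
All strict cycles in this proof satisfy~\eqref{eq:H} and consist of pairs with both supports. An index $j$ is a \emph{break} if $X_{\pi^{-1}(j)}\neq X_j$ and $X_{\pi^{-1}(j)}$ has an entry $f$ with $c_j\prec f\prec e_j$.

\begin{claim}\label{cl:break}
If the rows of a strict cycle do not lie in one piece, then the cycle or its mirror image has a break.
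\end{claim}

\begin{proof}
Going around the cycle, we find $j$ such that the last entry of $X'=X_j$ is after the last entry of $X=X_{\pi^{-1}(j)}$. By~\eqref{eq:H}, $e_j$ is an entry of $X'$. Let $f^-$ and $f^+$ be entries of $X$ properly left and properly right of $c_j$. If $j$ is not a break, then $e_j\prec f^+$, and hence $e_j\prec f^-$ by Lemma~\ref{lem:topology}\ref{t:cross}.

Now both pieces have entries on both sides of $c_j$. By Lemma~\ref{lem:topology}\ref{t:enclose}, both avoid $\sh(\hd(f^-))$. Both also avoid $\sh(c_j)\supseteq\sh(\hd(e_j))$. For $X$ this follows from~\ref{I1}. For $X'$ it follows from Lemma~\ref{lem:topology}\ref{t:enclose}, since $X'$ has entries on both sides of $c_{\pi(j)}\notin\sh(c_j)$. By Lemma~\ref{lem:topology}\ref{t:order}, $e_j$ is left of $f^-$ in $T_L$ as well. As $f^-$ is left of $c_j$ in $T_L$, we have a break in the mirror image.
\end{proof}

It suffices to find a coloring with $8$ colors in which no monochromatic strict cycle has a break, and to take its product with the mirror coloring.

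For a piece $X$ with at least one entry, let $B(X)$ be the smallest block containing all its entries. Apply Lemma~\ref{lem:levels} to the blocks, with a link $(B(X),\{e\})$ for each piece $X$ and each entry $e$ of $X$. Put $\lev(X)=\lev(B(X))$. If the entries of $X$ are between two entries of $X'$, then $\lev(X)\geq\lev(X')$.

For $p=(a,b)$, let $M(p)$ be the largest block that contains $b$ and has level greater than $\lev(X(p))$, if there is one. Say that $p$ \emph{sees} a vertex $v$ \emph{through} $e$ if $e$ is a private entry of $a$, $\hd(e)\leq v$, and $b\notin\sh(v)$. In a strict cycle, $p_i$ sees $c_i$ through $e_i$ whenever $e_i$ is private. Call $p$ \emph{closed} if $M(p)$ exists, $X(p)$ has no entry after $M(p)$, and $p$ sees no vertex after $M(p)$. The \emph{type} of $p$ is the first of the following cases that applies:
\begin{enumerate}[label=\textup{\arabic*.}]
\item $p$ is not closed;
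\item $X(p)$ has an entry in $M(p)$ before $b$;
\item $p$ sees a vertex of $M(p)$ through an entry before $M(p)$;
\item none of the above.
\end{enumerate}
Color $p$ by its type and the parity of $\lev(X(p))$.

Suppose that a monochromatic strict cycle has a break, and let $j$ be the largest one. Let $q$ be the pair with column $c_j$, let $X=X(q)$ and $X'=X_j$, and let $f$ be an entry of $X$ with $c_j\prec f\prec e_j$. By~\eqref{eq:H}, $e_j$ is private.

\begin{claim}\label{cl:p}
The cycle has a pair $p$ with $X(p)=X'$ whose column is before $c_j$.
\end{claim}

\begin{proof}
Let $g$ be the last entry of $X'$. Let $\calX$ consist of $X'$ and the pieces with an entry between $e_j$ and $g$. By Lemma~\ref{lem:topology}\ref{t:cross}, the members of $\calX$ other than $X'$ have all their entries between $e_j$ and $g$. In particular, $X\notin\calX$. The set $J=\{i\geq j:X_i\in\calX\}$ contains $j$ but not $\pi^{-1}(j)$. So there is $i\in J$ with $\pi(i)\notin J$.

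Suppose that $\pi(i)>j$. Then $X_{\pi(i)}\notin\calX$, so $e_{\pi(i)}$ is private by~\eqref{eq:H}. It is after $e_j$, and hence after $g$. The right support of $p_i$ is after $c_{\pi(i)}$ and not after $g$. Thus $\pi(i)$ is a break, contrary to the choice of $j$. So $\pi(i)<j$. The left support of $p_i$ is then before $e_j$, which forces $X_i=X'$. Take $p=p_i$.
\end{proof}

Let $b$ be the column of $p$. Since $X'$ has an entry before $b$, Lemma~\ref{lem:topology}\ref{t:cross} shows that all entries of $X$ are between that entry and $e_j$.

Next we choose $u<j$ such that $X_u=X$, the entry $e_u$ is private, and $q\in\{p_u,p_1\}$. Let $i$ be any index with $X_i=X$. If $e_i$ is private, then $e_i\prec e_j$ and so $i<j$. If $e_i$ is public, then $i=1$. Indeed, if $i=k$, then $k>j$, and by~\eqref{eq:H} the piece $X$ would have an entry after $c_k\succ e_j$. So we let $p_u=q$ if the chosen entry of the row of $q$ is private. Otherwise $q=p_1$, and we let $p_u$ be the pair with column $c_1$, whose piece is $X$ by~\eqref{eq:H}.

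\begin{claim}\label{cl:M}
All pairs of the cycle are closed, $\lev(X)=\lev(X')$, and $M(p)=M(q)$.
\end{claim}

\begin{proof}
By~\eqref{eq:block}, the block $D=B(e_j)-\{e_j\}$ contains $c_j$ and $f$. Since $a_j\not\leq c_u$, the entry $e_u$ is before $D$. Therefore $B(e_j)\subseteq B(X)$, and
\[
\lev(X')\leq\lev(X)\leq\lev(\{e_j\})\leq\lev(X')+1.
\]
By parity, $X$ and $X'$ have the same level $\ell$.

Suppose that $\lev(D)=\ell$. Then $B(e_j)$ has level $\ell$ too. By~\ref{L2}, some piece of level less than $\ell$ has an entry in $D$. But $D$ is between two entries of $X'$, so all entries of this piece are, and its level is at least $\ell$. This contradiction shows that $M(q)$ exists and contains $D$. In particular, $X$ has no entry after $M(q)$.

Suppose that $q$ sees a vertex $v$ after $M(q)$ through an entry $e$. Then $e\prec e_j\prec v$. As $X'$ has entries on both sides of $c_j\notin\sh(v)$, it avoids $\sh(v)$. By~\eqref{eq:under}, $\hd(e)\leq\hd(e_j)\leq c_j$, which is impossible because $q$ is a pair. So $q$ is closed, and hence so is every pair of the cycle.

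In particular $e_j\in M(p)$, and so $c_j\in M(p)$. Since the levels of $X$ and $X'$ agree, $M(p)=M(q)$.
\end{proof}

Write $M=M(q)$ and $\ell=\lev(X)$. Since $\lev(M)>\ell$, the piece $X$ has an entry outside $M$, necessarily before $M$. No entry of $X'$ is between two entries of $X$. So $X'$ has no entry in $M$ before $c_j$, and $p$ is not of type~2. Then neither is $q$. Consequently, $e_u$ is before $M$.

Let $J=\{i<j:c_i\in M\}$. This set is nonempty, because $b\in M$. We claim that
\begin{equation}\label{eq:J}
i\in J,\quad i\geq u\qquad\Longrightarrow\qquad\pi(i)\in J\cup\{j\}.
\end{equation}
The entry $e_i$ is private and $e_u\preceq e_i\prec f$. So $X_i=X$, or the entries of $X_i$ are between those of $X$. Thus $\lev(X_i)\geq\ell$. Also, the right support of $p_i$ is before $e_j$, so $\pi(i)\leq j$. Every block that properly contains $M$ has level at most $\ell$. If $c_{\pi(i)}$ were before $M$, then $M(p_i)$ would therefore lie before $M$. But $p_i$ is closed and sees $c_i\in M$. This proves~\eqref{eq:J}.

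If $u\notin J$, then every $i\in J$ exceeds $u$, and so $p_i\neq q$. By~\eqref{eq:J} we get $\pi(J)\subseteq J$, which is impossible as $\pi$ is cyclic. So $u\in J$, and $M(p_u)=M$ by~\eqref{eq:J}. The pair $p_u$ sees $c_u\in M$ through $e_u$. Hence the common type is~3.

Thus $p$ sees a vertex $v\in M$ through an entry $e$ before $M$. As $e$ is not between two entries of $X$, we have $e\prec e_u\prec v$. The piece $X$ has entries on both sides of $b\notin\sh(v)$, so it avoids $\sh(v)$. By~\eqref{eq:under}, $\hd(e)\leq\hd(e_u)\leq c_u$. So the row of $p$, which is not $a_u$, is below $c_u$. This contradicts strictness.
\end{proof}

\begin{corollary}\label{cor:components}
For a component $X$ of $G[W]$, let $I_X$ be the set of pairs in $I$ with row in $X$. Then $\chi(I)\leq64\max_X\chi(I_X)+2$.
\end{corollary}

\begin{proof}
Take $Z=\emptyset$. The pairs without left support contain no strict cycle, and neither do the pairs without right support. Apply Lemma~\ref{lem:pieces} to the others.
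\end{proof}

\subsection{Public entries}

In this subsection the instance is clean, and $Z$ is \emph{anchored} in the following sense. For every public entry $w$ there is a curve from the tail of $w$ to infinity that meets $G$ only in $G[Z]$, such that $w$ is an entry of every row $a$ for which $U(a)$ meets the curve.

We also assume for now that for each $(a,b)\in I$, the row $a$ has entries properly left and properly right of $b$. By Lemma~\ref{lem:cycle}, the pairs violating this can be colored with two colors.

For a row $a$, let $A(a)$ be the union of $U(a)$ and the piece containing $a$, if there is one. This is a connected set. If it has entries on both sides of a public entry $w$, then it meets the curve of $w$, as in the proof of Lemma~\ref{lem:topology}\ref{t:cross}. It can do so only in $U(a)$. Hence:
\begin{equation}\label{eq:side}
\parbox{0.85\textwidth}{If a public entry $w$ is not an entry of $a$, then all entries of $A(a)$ are on the same side of $w$.}
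\end{equation}

\begin{lemma}\label{lem:side}
Consider a strict cycle and a public entry $w$ with $\hd(w)\leq c_i$. Then all columns of the cycle, and all entries of the sets $A(a_j)$ with $j\neq i$, are on the same side of $w$. In particular, if $e_i$ is public, then either $i=k$ and all these nodes are before $e_k$, or $i=1$ and they are all after $e_1$.
\end{lemma}

\begin{proof}
Let $j\neq i$. Then $a_j\not\leq\hd(w)$, so~\eqref{eq:side} applies to $a_j$. The column $c_{\pi(j)}$ is between two entries of $a_j$, so it is on their side of $w$. By Lemma~\ref{lem:topology}\ref{t:ray}, $c_j$ is on the side of $e_j$. Thus $c_j$ and $c_{\pi(j)}$ are on the same side for all $j\neq i$, and this links all the columns. The last assertion now follows from Lemma~\ref{lem:cycle}.
\end{proof}

\begin{lemma}\label{lem:public}
The pairs with left support can be colored with $8$ colors so that, in every monochromatic strict cycle in which $e_k$ is public, $X_k=X_{\pi^{-1}(k)}$.
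\end{lemma}

\begin{proof}
The \emph{public blocks} are the blocks $B(w)$ with $w$ public, together with the block of all nodes. For a column $b$, let $\beta(b)$ be the smallest public block containing $b$. For a pair $p=(a,b)$ with left support, let $\lambda(p)$ be the first entry of $X(p)$, so that $\lambda(p)\prec b$. Let $\theta(p)$ be the smallest public block containing $\lambda(p)$ and $b$.

Apply Lemma~\ref{lem:levels} to the public blocks, with the links $(\theta(p),\beta(b))$. Let $M(p)$ be the largest public block that contains $b$ and has the same level as $\beta(b)$. The \emph{type} of $p$ is the first of the following cases that applies:
\begin{enumerate}[label=\textup{\arabic*.}]
\item $\lev(\theta(p))=\lev(\beta(b))$;
\item $X(p)$ has an entry in $M(p)$ before $b$;
\item $a$ has a private entry before $M(p)$ whose head is below a vertex of $M(p)$;
\item none of the above.
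\end{enumerate}
Color $p$ by its type and the parity of $\lev(\beta(b))$.

Consider a monochromatic strict cycle in which $w=e_k$ is public. Let $p=p_k$, let $b=c_{\pi(k)}$, and let $q$ be the pair with column $c_k$. We start with the following fact.
\begin{equation}\label{eq:dagger}
\parbox{0.85\textwidth}{Let $a\notin X(p)$ be a row that has an entry before $w$ and does not have the entry $w$. Then no entry of $X(p)$ is between two entries of $A(a)$.}
\end{equation}
Indeed, all entries of $A(a)$ are before $w$ by~\eqref{eq:side}. The union of $X(p)$ with a path from $a_k$ to the tail of $w$ is connected and disjoint from $A(a)$. So~\eqref{eq:dagger} follows from Lemma~\ref{lem:topology}\ref{t:cross}.

By Lemma~\ref{lem:side}, a public block containing $c_i$ also contains $c_{i+1},\dots,c_k$. Hence $\beta(c_1)\supseteq\dots\supseteq\beta(c_k)$. Put $m_i=\lev(\beta(c_i))$. These numbers are nondecreasing and have the same parity.

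\begin{claim}\label{cl:levels}
Let $p_u$ be rightward.
\begin{enumerate}
\item If $e_u$ is private, then $m_u=m_{\pi(u)}$.
\item If $e_u$ is public and $\pi(u)>\pi(k)$, then $X_u=X(p)$ and $m_{\pi(k)}=m_{\pi(u)}$.
\end{enumerate}
\end{claim}

\begin{proof}
If $e_u$ is private, then $\lambda(p_u)\preceq e_u\prec c_{\pi(u)}$. So $\theta(p_u)$ contains $e_u$, and hence $B(e_u)$. It then contains $c_u$, which is either between $e_u$ and $c_{\pi(u)}$ or in $B(e_u)$ by~\eqref{eq:block}. By~\ref{L1}, $m_{\pi(u)}\leq m_u+1$, and parity gives equality.

If $e_u$ is public, then $u=1$, and $e_1\prec\lambda(p)\prec b\prec c_{\pi(1)}$ by Lemma~\ref{lem:side}. The row $a_1$ also has an entry after $c_{\pi(1)}$. By~\eqref{eq:dagger}, $X_1=X(p)$. So $\theta(p_1)$ contains $\lambda(p)$, and hence $b$. We conclude as before.
\end{proof}

For each $t$ with $\pi(k)\leq t<k$ there is $u$ with $u\leq t<\pi(u)$, and the claim gives $m_t=m_{t+1}$. Hence $\beta(b)$ and $\beta(c_k)$ have the same level $m$. By~\eqref{eq:block} we have $c_k\in B(w)$. As $a_k\not\leq b$, the column $b$ is before $B(w)$. Therefore
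\[
\beta(c_k)\subseteq B(w)\subsetneq\beta(b),
\]
and $B(w)$ has the same level $m$ as its parent among the public blocks.

Suppose that the common type is~1. By~\ref{L2}, some pair $p'=(a',b')$ with left support satisfies $b'\in B(w)$ and $\lev(\theta(p'))<m=\lev(\theta(p))$. Since $b'\in\theta(p)$, the entry $\lambda(p')$ is before $\theta(p)$. So $\lambda(p')\prec\lambda(p)\prec b'$, and $X(p')\neq X(p)$. The row $a'$ has entries on both sides of $b'$. It does not have the entry $w$, because $\hd(w)\leq b'$. This contradicts~\eqref{eq:dagger}.

So the type is not~1. Then $\lambda(q)$ is before the block $M=M(p)=M(q)$. Write $q=p_u$, and suppose that $X(q)\neq X(p)$. The row $a_u$ has an entry after $c_k$. By~\eqref{eq:dagger}, $X(p)$ has no entry between $\lambda(q)$ and $c_k$. Thus $p$ is not of type~2, and neither is $q$. By Claim~\ref{cl:levels}, $e_u$ is private and $m_u=m$, so $c_u\in M$. As $q$ is not of type~2, the entry $e_u$ is before $M$. Hence the common type is~3.

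So $a_k$ has a private entry $e$ before $M$ with $\hd(e)\leq v$ for some $v\in M$. Then $e\prec\lambda(q)\preceq e_u\prec v$. By~\eqref{eq:under} we get $a_k\leq\hd(e_u)\leq c_u$, which contradicts strictness.
\end{proof}

We now drop the temporary assumption on the entries of rows.

\begin{lemma}\label{lem:anchored}
If the instance is clean, $Z$ is anchored, and every row has a public entry, then $\chi(I)\leq3\cdot10^5s$.
\end{lemma}

\begin{proof}
We spend two colors to restore the temporary assumption.

Let $X$ be a piece with an entry $e$. Let $w^-$ be the last public entry before $e$ and $w^+$ the first one after $e$, when they exist. Every row in $X$ has a public entry, so by~\eqref{eq:side} it has $w^-$ or $w^+$ as an entry. By Lemma~\ref{lem:common}, the pairs with row in $X$ can be colored with $68s$ colors. We split $I$ according to supports.

\emph{Both supports.} Take the product of the coloring of Lemma~\ref{lem:public}, its mirror image, and the coloring of Lemma~\ref{lem:pieces}. By Lemmas~\ref{lem:side} and~\ref{lem:public}, every monochromatic strict cycle satisfies~\eqref{eq:H}. So it lies in one piece, and $64^2\cdot68s$ colors suffice.

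\emph{Left support only.} Use the coloring of Lemma~\ref{lem:public}, and consider a monochromatic strict cycle. If $p_i$ is leftward, then $e_i$ is public. So $p_k$ is the only leftward pair, which means that $\pi(i)=i+1$ for $i<k$ and $\pi(k)=1$. By Lemma~\ref{lem:public}, $X_k=X_{k-1}$. If $k\geq3$, then $e_{k-1}$ is private and properly right of $c_1$, which would give $p_k$ right support. So $k=2$ and the cycle lies in one piece. Thus $8\cdot68s$ colors suffice. The case of right support only is the mirror image.

\emph{No support.} In a strict cycle all $e_i$ are public, so $k=2$. Orient each conflict from the pair with the earlier column to the pair with the later one. We show that this orientation is transitive. Let $(a,b)$, $(a',b')$, $(a'',b'')$ be a directed path. By Lemma~\ref{lem:side}, $a'$ reaches $b$ through an entry $e\prec b$, and $a''$ reaches $b'$ through an entry $e'$ that is before all entries of $a'$. Thus $e'\prec e\prec b'$, and~\eqref{eq:under} gives $a''\leq\hd(e)\leq b$. Symmetrically, $a\leq b''$. So the conflict graph is a comparability graph with no clique of size $s+1$, and $s$ colors suffice.

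In total we used at most $2+(64^2+16)\cdot68s+s\leq3\cdot10^5s$ colors.
\end{proof}

\subsection{Proof of the main theorem}

The last step is a layering of $W$, a variant of the unfolding of Streib and Trotter~\cite{ST}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $s=\max\{2,\se(P)\}$, and take the instance given by Theorem~\ref{thm:reduction}.

Let $X$ be a component of $G[W]$, and let $Y_X$ be the set of those $v\in Y$ whose shadow avoids $X$. This is a downset of $Y$, and by~\ref{I1} it contains all columns of $I_X$. So $G[X\cup Y_X]$ and $I_X$ form a clean instance. By Corollary~\ref{cor:components}, it remains to bound $\chi$ for clean instances.

Consider a clean instance, and delete every vertex of $W$ that has no entry. Let $X$ be a component of $G[W]$. It lies in the unbounded face of $G[Y]$, so some $o\in X$ is incident with the unbounded face of $G[X\cup Y]$. Define subsets of $X$ by
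\[
O_0=\{o\},\qquad Z_i=\bigcup_{v\in O_i}U(v),\qquad O_{i+1}=\{v\in X:U(v)\cap Z_i\neq\emptyset\}.
\]
The sets $O_0\subseteq Z_0\subseteq O_1\subseteq Z_1\subseteq\cdots$ are connected and exhaust $X$. The \emph{depth} of a row $a\in X$ is the least $i$ such that $U(a)$ meets $Z_i$. For such a row, $U(a)\subseteq Z_{i+1}$. Hence rows whose depths differ by at least $2$ have disjoint sets $U(a)$.

Let $I_{X,i}$ be the set of pairs whose row lies in $X$ and has depth $i$, viewed as an instance in $G[X\cup Y]$. We check that $Z=Z_i$ is anchored. Given a public entry $w$, go backwards from its tail along a directed path to a vertex of $O_i$, then within $O_i$ to $o$, and then to infinity. If $i\geq1$ and $a$ has depth $i$, then $U(a)$ avoids $O_i$. If $i=0$, then $o$ is on the directed path. In either case $U(a)$ can meet the curve only in the directed path, and then $w$ is an entry of $a$. Moreover, every row of depth $i$ reaches $Z_i$, and so has a public entry. By Lemma~\ref{lem:anchored}, $\chi(I_{X,i})\leq3\cdot10^5s$.

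Now fix a parity. Keep only the pairs whose rows have depth of this parity, and keep only the vertices of $W$ above these rows. In each component of what remains of $W$, all rows come from the same $X$ and have the same depth. Applying Corollary~\ref{cor:components} to both parities, we see that every clean instance satisfies
\[
\chi(I)\leq2\,(64\cdot3\cdot10^5s+2).
\]
Altogether,
\[
\dim(P)\leq4\Bigl(64\cdot2\,(64\cdot3\cdot10^5s+2)+2\Bigr)+12\leq10^{10}s\leq2\cdot10^{10}\se(P).\qedhere
\]
\end{proof}

\section{Applications}\label{sec:applications}

A constant-factor approximation of dimension was known for posets given with a planar diagram~\cite{PD2}. For planar cover graphs, the algorithm of~\cite{PD1} uses $\mathcal{O}(\dim(P)^8)$ linear extensions.

\begin{corollary}
There is a polynomial-time algorithm that, given a poset $P$ with a planar cover graph, outputs at most $C\cdot\se(P)\leq C\cdot\dim(P)$ linear orders whose intersection is $P$.
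\end{corollary}

\begin{proof}
The reductions behind Theorem~\ref{thm:reduction} can be carried out in polynomial time~\cite{PD1}. Our proof has a constant number of stages. Each stage partitions the current sets of pairs using only reachability, the two trees, shadows, and Lemma~\ref{lem:levels}, and we process all the parts. The final parts have no strict cycle, or have a comparability graph of conflicts, or are aligned with respect to explicit orders. In the last case, each value of the coloring $\gamma$ from Theorem~\ref{thm:aligned} is found by reachability tests in a digraph on the pairs. None of these steps requires knowing $s$. Finally, topological sorting turns each color class into a linear extension that reverses all its pairs.
\end{proof}

Theorem~\ref{thm:aligned} also applies outside the planar setting.

\begin{corollary}
Let $P$ be the incidence poset of finitely many points and finitely many upper halfplanes in $\mathbb{R}^2$. Then $\se(P)\leq\dim(P)\leq\max\{2,\se(P)\}+1$.
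\end{corollary}

\begin{proof}
Order the points by increasing abscissa and the halfplanes by decreasing slope. Two lines cross at most once, so the set of nonincident point--halfplane pairs is aligned. Hence $\max\{2,\se(P)\}$ linear extensions reverse all these pairs. Add one more, which lists the points and then the halfplanes, each in the order opposite to that of the first extension.
\end{proof}

\section{Open problems}\label{sec:open}

Our constant is surely far from the truth. It comes from multiplying several colorings that could probably be combined more economically.

\begin{problem}
Determine the least $C$ such that $\dim(P)\leq C\cdot\se(P)+\mathcal{O}(1)$ for all posets $P$ with planar cover graphs. Is $C=2$ enough, as it is for those with a least element~\cite{BMT}?
\end{problem}

Planarity is used throughout Section~\ref{sec:planar}, and our methods do not settle the following conjecture.

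\begin{conjecture}[\cite{PD1}]
For every $t$, posets whose cover graphs have no $K_t$ minor have dimension bounded by a function of their standard example number.
\end{conjecture}

\begin{thebibliography}{99}

\bibitem{PD1} H.~S. Blake, J.~Hodor, P.~Micek, M.~T. Seweryn, and W.~T. Trotter. Planarity and dimension~I. arXiv:2510.18603, 2025.

\bibitem{PD2} H.~S. Blake, J.~Hodor, P.~Micek, M.~T. Seweryn, and W.~T. Trotter. Planarity and dimension~II. arXiv:2607.09294, 2026.

\bibitem{BMT} H.~S. Blake, P.~Micek, and W.~T. Trotter. Boolean dimension and dim-boundedness: Planar cover graph with a zero. Preprint, 2022.

\bibitem{Gyarfas} A.~Gy\'arf\'as. On the chromatic number of multiple interval graphs and overlap graphs. \emph{Discrete Math.} 55:161--166, 1985.

\bibitem{JMOW} G.~Joret, P.~Micek, P.~Ossona de Mendez, and V.~Wiechert. Nowhere dense graph classes and dimension. \emph{Combinatorica} 39:1055--1079, 2019. arXiv:1708.05424.

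\bibitem{JMPW} G.~Joret, P.~Micek, M.~Pilipczuk, and B.~Walczak. Cliquewidth and dimension. In \emph{Proc.\ ACM--SIAM Symposium on Discrete Algorithms}, 2024.

\bibitem{Kelly} D.~Kelly. On the dimension of partially ordered sets. \emph{Discrete Math.} 35:135--156, 1981.

\bibitem{KP} B.~Keszegh and D.~P\'alv\"olgyi. An abstract approach to polychromatic coloring: shallow hitting sets in ABA-free hypergraphs and pseudohalfplanes. arXiv:1410.0258.

\bibitem{KMT} J.~Kozik, P.~Micek, and W.~T. Trotter. Dimension is polynomial in height for posets with planar cover graphs. \emph{J. Combin. Theory Ser.~B} 165, 2024.

\bibitem{Newman} M.~H.~A. Newman. \emph{Elements of the Topology of Plane Sets of Points}. Cambridge University Press, second edition, 1951.

\bibitem{ST} N.~Streib and W.~T. Trotter. Dimension and height for posets with planar cover graphs. \emph{European J. Combin.} 35:474--489, 2014.

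\bibitem{TM} W.~T. Trotter and J.~I. Moore. The dimension of planar posets. \emph{J. Combin. Theory Ser.~B} 22:54--67, 1977.

\end{thebibliography}

\end{document}
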